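# Bertini's theorem fails for the singularities of the minimal model program in every positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every characteristic $p>0$ we construct a terminal projective variety, of dimension $O(\log\log p)$, whose general hyperplane section is not log canonical in any projective embedding. This answers negatively the Bertini question for terminal, canonical, klt and log canonical singularities. We also find klt counterexamples in dimension three and canonical counterexamples in dimension four. Both dimensions are the smallest possible. The examples come from Schröer's method of improving singularities by twisting with an infinitesimal group scheme.

## 1. Introduction

We work over an algebraically closed field $k$ of characteristic $p>0$. In characteristic zero, Reid's argument [Re] shows that the singularities of the minimal model program pass to general hyperplane sections. This underlies many inductions on dimension. The argument applies Bertini's theorem to a base point free linear system, so it is not available over $k$.

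**Question.** If $X\subset\mathbb P^N_k$ is terminal, canonical, klt or log canonical (lc), does a general hyperplane section have the same property?

Sato and Takagi asked this for threefolds [ST, Question 1.1], and Sato asked it in general [Sa, Question 1.1]. Tanaka also lists it as open [Ta, Remark 5.13].

### Previous results

The known answers are all positive.

- The answer is yes for terminal and canonical threefolds in every characteristic. It is also yes for klt threefold pairs with standard coefficients if $p>5$ (Sato–Takagi [ST]).
- It is yes for klt and lc threefolds if $p>3$ (Sato [Sa]).
- In every dimension, the *generic* hyperplane section, which is a scheme over an imperfect field, inherits these properties (Tanaka [Ta]). Sato showed that in characteristics 2 and 3 a klt surface over an imperfect field need not be geometrically klt [Sa].

For related classes of singularities the picture is mixed. Bertini's theorem holds for $F$-pure and strongly $F$-regular singularities [SZ]. It fails for weak normality [CGM] and for test ideals [By]. Polstra and Simpson recently disproved it for $F$-rationality, using a specially embedded ninefold in characteristic 2 [PS].

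### New results

**Theorem A.** *For every $p$ there is a projective variety $X$ with terminal hypersurface singularities, of dimension less than $4\log_2\log_2p+26$, with the following properties.*

1. *For every embedding $X\subset\mathbb P^N$, a general hyperplane section is normal, has isolated singularities, and is not lc.*
2. *The pair $(X,H)$ is not lc for any effective ample Cartier divisor $H$.*

So the answer is no for all four classes in every characteristic, and changing the embedding does not help.

For low dimensions, put $S_0=1$ and $S_{i+1}=S_i(S_i+1)$. Thus $S_1,S_2,\ldots=2,6,42,1806,\ldots$

**Theorem B.** *There are projective varieties as follows. Each conclusion holds for every projective embedding.*

1. *For $n\ge3$ and $p<2S_{n-2}$, a klt $n$-fold whose general hyperplane section is not lc. This covers $p\le3$ in dimension 3, $p\le11$ in dimension 4, and $p\le83$ in dimension 5.*
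2. *For $p\le5$, a canonical Gorenstein fourfold whose general hyperplane section is not lc.*
3. *For $p=3$, a terminal Gorenstein fivefold whose general hyperplane section is not terminal.*

Together with [ST] and [Sa], this completes the answer in dimension three: **Bertini's theorem for klt threefolds, and for lc threefolds, holds if and only if $p\ge5$.** By [ST], the dimension in (2) is also optimal.

The last theorem treats pairs and small multiples of hyperplane sections.

**Theorem C.** *Let $p$ be any prime.*

1. *There is a klt pair $(\mathbb P^3,\Delta)$ such that $(H,\Delta|_H)$ is not lc for a general surface $H$ of any given degree.*
2. *For every $c>0$ there is a quasi-projective terminal Gorenstein variety $W$ such that $(W,cH)$ is not lc for any effective ample Cartier divisor $H$.*

We do not decide the Question for terminal fourfolds, or for fixed $n\ge4$ and $p\gg0$.

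### The idea

Schröer [Sc] twists a singular scheme by a torsor under an infinitesimal group scheme. This can remove singularities where the action is free, while the singularities at fixed points remain.

Let $q$ be a power of $p$, and let $Y=\{y^q+f(x)=0\}\times\mathbb A^1_z$. The group $\alpha_q$ acts on $Y$ by $y\mapsto y+\lambda z$. Twisting by the torsor $\tau^q=t$ over the $t$-line gives

$$y^q+tz^q+f(x)=0.$$

For $q=2$ and $f=x^3$, this is the one singularity that survives on Schröer's del Pezzo surface [Sc, proof of Theorem 8.2].

We choose $f$ so that $Y$ is not lc but the twist is terminal. The twist is singular only along the $t$-axis. On a hyperplane section, $t$ becomes a function of the other coordinates, and this undoes enough of the twist to destroy log canonicity.

## 2. Two estimates for discrepancies

Let $A_X(E)$ denote the log discrepancy of a prime divisor $E$ on a normal birational model of $X$. Then $X$ is lc if $A_X(E)\ge0$ for all $E$, and klt if $A_X(E)>0$ for all $E$. It is canonical if $A_X(E)\ge1$ for all exceptional $E$, and terminal if $A_X(E)>1$ for all exceptional $E$. We never assume resolution of singularities.

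**Lower bounds.** Let $\nu=\operatorname{ord}_E$, with uniformizer $\varpi$. Since $k$ is perfect, both $E$ and the model are smooth at the generic point of $E$. Let $\Lambda$ be the stalk of $\Omega^1(\log E)$ there. For a rational $j$-form $\beta$, put

$$\nu(\beta)=\sup\{m:\beta\in\varpi^m\textstyle\bigwedge^j\Lambda\}.$$

The module $\Lambda$ contains $dg/g$ for every rational function $g\neq0$. Hence

$$\nu(dg)\ge\nu(g),\qquad \nu(\beta\wedge\beta')\ge\nu(\beta)+\nu(\beta'),\qquad A_X(E)=\nu(\omega).\tag{2.1}$$

In the last formula $X$ is Gorenstein, and $\omega$ generates $\omega_X$ at the generic point of the centre of $E$.

**Upper bounds.** Let $P$ be a smooth variety with local parameters $\xi_1,\dots,\xi_n$ at a closed point $o$. Give them positive rational weights $w_i$. Write $w(G)$ and $\operatorname{in}(G)$ for the weighted order and the initial form of $G\in\mathcal O_{P,o}$.

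**Lemma 1.** *Let $V=\{G_1=\dots=G_c=0\}$ be a normal subvariety of codimension $c$ through $o$. Suppose the forms $\operatorname{in}(G_j)$ cut out a nonempty subscheme of codimension $c$ in $\mathbb G_m^n$. Put $\delta=\sum w_i-\sum w(G_j)$.*

*(a) If $\delta<0$, then $V$ is not lc.*

*(b) If $H\ni o$ is an effective Cartier divisor on $V$ and $\gamma>\max(0,\delta/\min w_i)$, then $(V,\gamma H)$ is not lc.*

*(c) If the $w_i$ are integers with gcd $1$, $\delta=1$ and $\dim V\ge2$, then $V$ is not terminal.*

For $c=1$, the hypothesis says that $\operatorname{in}(G_1)$ is not a monomial.

*Proof.* After scaling, we may assume that $w\in\mathbb Z^n$ is primitive. Shrink $P$ so that $\xi:P\to\mathbb A^n$ is étale and $o$ is the only point over the origin.

Completing $w$ to a basis of $\mathbb Z^n$ gives a morphism $\mathbb A^1\times T\to\mathbb A^n$ of the form $\xi_i=s^{w_i}\chi_i$. Here $T$ is an $(n-1)$-dimensional torus and the $\chi_i$ are characters. This morphism identifies $\{s\ne0\}$ with $\mathbb G_m^n$. Let $\pi:P'\to P$ be its base change, and identify $T$ with the divisor $\{s=0\}\subset P'$. Then

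$$K_{P'}=\pi^*K_P+\Big(\sum w_i-1\Big)T.$$

Let $V'\subset P'$ be defined by the $c$ functions $\pi^*G_j/s^{w(G_j)}$. By hypothesis, $V'\cap T$ is nonempty of dimension $n-c-1$. So no component of $V'$ lies in $T$. Also $V'\setminus T$ is an open subscheme of $V$. Thus $V'$ is an integral local complete intersection, birational to $V$. Adjunction gives

$$\omega_{V'}=\pi^*\omega_V\big((\delta-1)T|_{V'}\big).$$

Let $E$ be a component of $\{s=0\}$ on the normalization of $V'$, and put $\mu=\operatorname{ord}_Es\ge1$. The centre of $E$ on $V$ is $o$, and $\operatorname{ord}_E\xi_i=\mu w_i$. The conductor is effective, so

$$A_V(E)\le1+\mu(\delta-1)\le\mu\delta.$$

This proves (a) and (c). Part (b) follows because $\operatorname{ord}_EH\ge\mu\min w_i$. ∎

## 3. The twisted hypersurfaces

Fix powers $1<q\le e$ of $p$. We take $e=q$ except in Theorem B(3). Fix integers $a_1,\dots,a_r\ge2$ prime to $p$, where $r\ge1$. Put

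$$f=\sum_i x_i^{a_i},\qquad \sigma=\sum_i\frac1{a_i},\qquad \varepsilon=\sigma+\frac1q+\frac1e-1 .$$

### Construction

Choose an integer $\ell<0$ with $\ell\equiv1\pmod e$ and $\ell\equiv0\pmod{a_1\cdots a_r}$. Write $\xi=(x_1,\dots,x_r,y,z)$ and

$$(l_1,\dots,l_{r+2})=\Big(\frac{\ell}{a_1},\dots,\frac{\ell}{a_r},\frac{\ell-1}q,\frac{\ell-1}e\Big).$$

These are negative integers. Let $P\to\mathbb P^1$ be the projective bundle with the following bihomogeneous coordinates: $u,v$ of bidegree $(1,0)$, $s$ of bidegree $(0,1)$, and $\xi_i$ of bidegree $(l_i,1)$.

The open set $\{s=1\}$ is a vector bundle. Let $Z\cong\mathbb P^1$ be its zero section, with ideal $I=(\xi)$. In this vector bundle define

$$C=\{F=0\},\qquad F=uy^q+vz^e+f(x).$$

On the chart $u=1$, $v=t$, the derivatives of $F$ include $z^e$ and $a_ix_i^{a_i-1}$. The other chart is symmetric. So $C$ is smooth outside $Z$.

For a projective version, choose $N$ with

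$$N-1>2\max(e,a_1,\dots,a_r),\qquad \ell+N-1\ge1.$$

Homogenize $F$ with powers of $s$ to have bidegree $(\ell,N)$. Consider the linear system spanned by this form and by all monomials of bidegree $(\ell,N)$ of degree at least $N-1$ in $\xi$.

Each monomial in $\xi$ of degree $N-1$ or $N$ may be multiplied here by an arbitrary form in $u,v$ of a certain positive degree. So on the chart $u=\xi_j=1$, the system contains the function $1$ and all the affine coordinates. The same holds on $v=\xi_j=1$. These charts cover $P\setminus Z$. By the classical Bertini theorem, a general member is smooth outside $Z$. Let $X$ be its connected component containing $Z$.

Both $C$ and $X$ are hypersurfaces of dimension $r+2\ge3$ that are smooth outside a curve. They are therefore normal varieties.

At a point $o\in Z$ with $t=t_0$, replace $t$ by $t-t_0$ and $y$ by $y+t_0^{1/q}z^{e/q}$. This preserves $I$. The equation at $o$ becomes

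$$G=y^q+tz^e+f(x)+R,\qquad R\in I^{N-1},\tag{3.1}$$

with $R=0$ for $C$. At the point $u=0$, the same holds with $(y,q)$ and $(z,e)$ interchanged.

### Singularities of the total space

For an integer $d\ge1$, define

$$\Phi(d)=\Big\lceil\frac dq\Big\rceil+\Big\lceil\frac de\Big\rceil+\sum_i\Big\lceil\frac d{a_i}\Big\rceil-d\ \ge\ \varepsilon d .$$

**Proposition 2.** *If $\varepsilon>0$, then $C$ and $X$ are canonical. If $\Phi(d)\ge2$ for all $d\ge1$, they are terminal.*

*Proof.* Let $E$ be a divisor with centre in $Z$, and let $\nu=\operatorname{ord}_E$. It suffices to find $d\ge1$ with $A(E)\ge\Phi(d)$. We use (3.1) at a point of the centre. The argument is the same with $y$ and $z$ interchanged.

Put

$$d=\min\{q\nu(y),\ e\nu(z),\ a_1\nu(x_1),\dots,a_r\nu(x_r)\}\ge1 .$$

By the choice of $N$, every element of $I^{N-1}$ has value greater than $d$. This applies to $R$, $\partial_tR$ and $x_i\partial_{x_i}R$. Since $G=0$ and $\nu(t)\ge0$, the minimum cannot be attained by $y^q$ alone. So there are two cases.

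If $e\nu(z)=d$, then $\nu(\partial_tG)=d$. We write a generator of the canonical sheaf as

$$\omega=\frac{dx_1\wedge\dots\wedge dx_r\wedge dy\wedge dz}{\partial_tG}.$$

If $a_i\nu(x_i)=d$, then $\nu(x_i\partial_{x_i}G)=d$, because $p\nmid a_i$. We write

$$\omega=\pm\frac{x_i\;dt\wedge\bigwedge_{j\ne i}dx_j\wedge dy\wedge dz}{x_i\partial_{x_i}G}.$$

In both cases (2.1) gives

$$A(E)\ge\nu(y)+\nu(z)+\sum_j\nu(x_j)-d\ge\Phi(d).\qquad∎$$

### Singularities of hyperplane sections

Embed $X$ in any projective space, and let $H$ be a general hyperplane section. Then $H$ is smooth outside $Z$, and it meets $Z$ transversally in a nonempty finite set where $u\neq0$. In particular $H$ is normal.

Let $o\in H\cap Z$, and lift a local equation of $H$ to $h\in\mathcal O_{P,o}$. Transversality says that $\partial_th(o)\ne0$. So $\{h=0\}$ is smooth, with local parameters $x,y,z$. On it, $t=\varphi(x,y,z)$ for a power series $\varphi$ without constant term. Thus $H$ is given at $o$ by

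$$y^q+\varphi(x,y,z)\,z^e+f(x)+R=0,\qquad R\in(x,y,z)^{N-1}.\tag{3.2}$$

**Proposition 3.** *Let $e=q$ and $M=\max(q+1,a_1,\dots,a_r)$. If $\varepsilon<1/(qM)$, then $X$ satisfies conclusions (1) and (2) of Theorem A.*

*Proof.* Put $\theta=1/M$ and use the weights

$$w(x_i)=\frac1{a_i},\qquad w(y)=\frac1q,\qquad w(z)=\frac{1-\theta}q,\qquad w(t)=\theta.\tag{3.3}$$

All of them are at least $\theta$. So $w(R)>1$ and $w(\varphi)\ge\theta$.

Equation (3.2) has weighted order $1$. Its initial form is congruent to $y^q+f$ modulo $z$, so it is not a monomial. Here $\delta=\varepsilon-\theta/q<0$. By Lemma 1(a), $H$ is not lc.

At any point of $Z$, equation (3.1) has initial form $y^q+tz^q+f$, and $\delta=\theta+\varepsilon-\theta/q<\theta$. Every effective ample divisor meets $Z$. So Lemma 1(b) gives the second conclusion. ∎

*Proof of Theorem B(2).* Take $e=q$ and the following data.

| $p$ | $q$ | $(a_1,a_2)$ | $\varepsilon$ | $qM$ |
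|---|---|---|---|---|
| 2 | 4 | (3, 5) | 1/30 | 20 |
| 3 | 3 | (5, 7) | 1/105 | 21 |
| 5 | 5 | (2, 9) | 1/90 | 45 |

In each row $0<\varepsilon<1/(qM)$, so Propositions 2 and 3 apply. ∎

*Proof of Theorem B(3).* Take $p=q=3$, $e=9$ and $(a_1,a_2,a_3)=(4,5,7)$. Then $\varepsilon=47/1260$, so $\Phi(d)>1$ for $d\ge27$. For $d=1,\dots,26$, the values of $\Phi$ are

$$4,3,2,2,2,2,2,2,2,3,3,2,3,2,2,3,3,2,3,2,3,4,3,2,3,3 .$$

So the fivefold $X$ is terminal.

Give $(x_1,x_2,x_3,y,z)$ the weights $(5,4,3,7,2)$, whose sum is $21$. Equation (3.2) has weighted order $20$, and its initial form is congruent to $x_1^4+x_2^5$ modulo $z$. By Lemma 1(c), $H$ is not terminal. ∎

## 4. Proof of Theorem A

We need $\varepsilon$ to be very small while $\Phi\ge2$. We first approximate by unit fractions and then repeat the exponents. This is in the spirit of the use of Sylvester's sequence by Esser, Totaro and Wang [ETW].

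**Lemma 4.** *Let $0<\rho<1$ and $L\ge3$. There are integers $b_1,\dots,b_n\ge2$, prime to $p$, with $b_n=\max b_i>L$, such that*

$$0<\sum_i\frac1{b_i}-\rho<\frac1{Lb_n},\qquad n\le4+\lceil\log_2\log_3L\rceil .$$

*Proof.* Put $\lambda_0=1/\rho>1$. As long as $\lambda_{i-1}\le2L$, let $b_i$ be the least integer prime to $p$ that exceeds $\lambda_{i-1}$. Define $\lambda_i$ by

$$1/\lambda_i=1/\lambda_{i-1}-1/b_i .$$

Since $b_i\le\lambda_{i-1}+2$, we have $\lambda_i\ge\lambda_{i-1}(\lambda_{i-1}+2)/2$. Hence $\lambda_3>6$ and $\lambda_{3+j}>2\cdot3^{2^j}$, whenever these are defined. The process therefore reaches some $\lambda=\lambda_{n-1}>2L$, with $n$ bounded as stated.

Let $b_n$ be the largest integer prime to $p$ that is less than $\lambda$. Then $b_n\ge\lambda-2>L$, and

$$0<\sum_i\frac1{b_i}-\rho=\frac1{b_n}-\frac1\lambda\le\frac2{b_n\lambda}<\frac1{Lb_n}.$$

Finally let $i<n$. If $\lambda_{i-1}\le2$, then $b_i\le4<\lambda$. Otherwise $\lambda\ge\lambda_i\ge\lambda_{i-1}b_i/2>b_i$. In both cases $b_i\le b_n$. ∎

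**Repetition.** Let $e=q\ge3$. Suppose $b_1,\dots,b_n$ are prime to $p$ and $\sum1/b_i>1-2/q$. Let $\kappa$ be a positive integer prime to $p$. Let the list $(a_i)$ consist of $\kappa$ copies of each number $\kappa b_i$. Then $\sigma=\sum1/b_i$, so $\varepsilon>0$. Define

$$B(j)=\sum_i\Big\lceil\frac j{b_i}\Big\rceil-\Big(1-\frac2q\Big)j,\qquad \Psi(d)=\sum_i\Big\lceil\frac d{a_i}\Big\rceil-\Big(1-\frac2q\Big)d .$$

For $j\ge1$ we have $B(j)\ge\varepsilon j>0$. Looking at denominators gives $B(j)\ge1/q$, and $B(j)\ge2/q$ if $q$ is even. For $d\ge1$ and $j=\lceil d/\kappa\rceil$,

$$\Phi(d)\ge\Psi(d)=\kappa B(j)+\Big(1-\frac2q\Big)(\kappa j-d).\tag{4.1}$$

*Proof of Theorem A for odd $p$.* Take $q=p$ and $\kappa=4$. Apply Lemma 4 with $\rho=1-2/p$ and $L=4p$. Then $M=4b_n$ and $0<\varepsilon<1/(pM)$.

If $d$ is even, then $\Phi(d)$ is even and positive. If $d$ is odd, then $4j-d\ge1$, and (4.1) gives

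$$\Phi(d)\ge\frac4p+1-\frac2p>1.$$

So $\Phi(d)\ge2$ for all $d$, and Propositions 2 and 3 apply.

Since $\log_3(4p)\le2\log_2p$, we have $n<6+\log_2\log_2p$. Hence $\dim X=4n+2$ satisfies the stated bound. ∎

*Proof of Theorem A for $p=2$.* Take $q=4$, $\kappa=3$ and $(b_i)=(3,7,41)$. Then $\varepsilon=1/1722$ and $qM=492$. By (4.1), $\Phi(d)\ge3/2$, so $\Phi(d)\ge2$. Propositions 2 and 3 apply, and $\dim X=11$. ∎

## 5. Proof of Theorem B(1)

A cyclic quotient of $C$ forces the series $\varphi$ in (3.2) to vanish to high order, so $\varepsilon$ no longer needs to be very small. Veronese subrings of similar hypersurfaces are also used in [PS].

We use the following standard facts.

- Suppose a finite group of order prime to $p$ acts on a normal variety, freely in codimension one. Then the variety is klt, respectively lc, if and only if the quotient is [Ko, Corollary 2.43].
- A direct summand of an $F$-finite regular ring is strongly $F$-regular [HH, Theorem 3.1].
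- A strongly $F$-regular $\mathbb Q$-Gorenstein variety is klt [HW, Theorem 3.3].
- A general hyperplane section of a normal variety is normal [Se].

**Lemma 5.** *If $r\ge1$ and $p<2S_r$, there are $a_1,\dots,a_r\ge2$, prime to $p$, with $1/p<1-\sigma<2/p$.*

*Proof.* We can always append very large exponents, so assume $r$ is minimal. If $r=1$, take $a_1=3$ for $p=2$ and $a_1=2$ for $p=3$.

If $r\ge2$, put $S=S_{r-1}$, so that $2S<p$. Take $a_i=S_{i-1}+1$ for $i<r$. Then $1-\sum_{i<r}1/a_i=1/S$.

Put $g(a)=1/S-1/a$, and let $a_r$ be the least integer $a>S$ with $g(a)>1/p$. Since $g(2S)>1/p$, we have $a_r\le2S$. So all the $a_i$ are less than $p$.

If $a_r=S+1$, then $g(a_r)=1/S_r<2/p$. Otherwise $g(a_r)<2g(a_r-1)\le2/p$. ∎

Take $r=n-2$, $e=q=p$ and these exponents. Then $\varepsilon>0$, so $C$ is canonical.

Put $\Gamma=pa_1\cdots a_r$. Write $C=\operatorname{Spec}_{\mathbb P^1}\mathcal A$, and grade $\mathcal A$ by

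$$\deg x_i=\Gamma/a_i,\qquad \deg y=\deg z=\Gamma/p .$$

Choose a rational number $\eta$ and a prime $m$ with

$$0<\eta<\min(1-\sigma-1/p,\ 1/\Gamma),\qquad m>\Gamma/\eta .$$

Define the projective $n$-fold

$$X'=\operatorname{Proj}_{\mathbb P^1}\mathcal A[s_0],\qquad \deg s_0=m .$$

**The variety $X'$ is klt.** The open set $\{s_0\ne0\}$ is $C/\mu_m$. The group $\mu_m$ has order prime to $p$. It fixes $Z$ and acts freely outside $Z$. Hence this open set is klt.

The rest of $X'$ is covered by the spectra of the degree zero parts of the rings $\mathcal A(U)[s_0,1/\xi_i]$, for affine open $U\subset\mathbb P^1$. These rings are regular, so the charts are strongly $F$-regular.

Each chart is a geometric quotient of a smooth variety by $\mathbb G_m$ acting with finite stabilizers. It is therefore $\mathbb Q$-factorial: the preimage of a prime divisor supports an invariant Cartier divisor, and a multiple of that divisor descends. So these charts are klt too.

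**Its hyperplane sections are not lc.** Let $H$ be a general hyperplane section in any embedding. It is normal, and it meets the complete curve $Z\subset C/\mu_m$ transversally at some point $o$. Its preimage $\widetilde H\subset C$ is smooth outside finitely many points, hence normal.

A local equation of $H$ lifts to a $\mu_m$-invariant function of $t,x,y,z$. The coordinate change leading to (3.1) is equivariant. So $\widetilde H$ has equation (3.2) with $R=0$. The series $\varphi$ is invariant, by uniqueness in the implicit function theorem.

Every monomial of $\varphi$ thus has degree at least $m$ in our grading. Its ordinary degree is therefore at least $m/\Gamma$. Use the weights

$$w(x_i)=1/a_i,\qquad w(y)=1/p,\qquad w(z)=\eta .$$

All of them are at least $\eta$, so $w(\varphi)\ge\eta m/\Gamma>1$. The initial form of (3.2) is then $y^p+f$, and

$$\delta=\sigma+1/p+\eta-1<0 .$$

By Lemma 1(a), $\widetilde H$ is not lc. The group $\mu_m$ acts freely on $\widetilde H$ outside a finite set, so $H$ is not lc either. ∎

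## 6. Proof of Theorem C

### Part (1)

Let $D=\{uy^p+vz^p=0\}\subset\mathbb P^3$. Put $\Delta=\gamma D$, where $\gamma$ is rational and

$$\frac1p+\frac1{p+1}<\gamma<\frac2p .$$

Blow up the line $Z=\{y=z=0\}$. In the chart $y=y_1z$, the strict transform of $D$ is $uy_1^p+v=0$. This is smooth and transversal to the exceptional divisor, and the other chart is symmetric. The exceptional divisor has log discrepancy $2-\gamma p>0$, and $\gamma<1$. So $(\mathbb P^3,\Delta)$ is klt.

A general surface $H$ meets $Z$ transversally. As in (3.2), $D|_H$ has local equation $y^p+\varphi(y,z)z^p$ at a point of $H\cap Z$, with $\varphi(0)=0$. For the weights $w(y)=p+1$ and $w(z)=p$, this equation has order $p(p+1)$. The weighted blow-up of $H$ therefore has log discrepancy $2p+1-\gamma p(p+1)<0$. ∎

### Part (2)

We amplify the example by taking fibre powers, a device used for a different purpose in [CEKZ].

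Choose a power $q\ge3$ of $p$ with $2/q<c$. Apply Lemma 4 with $\rho=1-2/q$ and $L=q^2(q+1)$, and repeat the exponents with $\kappa=q+1$. Then $M=\kappa b_n$. By Lemma 4 and (4.1),

$$0<\varepsilon M<1/q^2,\qquad \Psi(d)>1\ \text{ for } d\ge1,\qquad \Psi(0)=0 .$$

Let $W$ be the fibre product of $q-1$ copies of $C$ over $\mathbb P^1$. On the chart $u=1$ its equations are

$$g_j+f(x_{j1},\dots,x_{jr})=0,\qquad g_j=y_j^q+tz_j^q,\qquad 1\le j\le q-1 .$$

The closed fibres of the flat morphism $C\to\mathbb P^1$ are isomorphic to $\{y^q+f=0\}\times\mathbb A^1$. This hypersurface is irreducible, and it is smooth outside the locus $x=0$, which has codimension $r\ge2$. Hence $W$ is a normal variety and a local complete intersection. It is smooth wherever each of the $q-1$ vectors $(x_{j1},\dots,x_{jr})$ is nonzero.

**The pair $(W,cH)$ is not lc.** The divisor $H$ meets the zero section, which is a complete curve. At a point of intersection, make the coordinate change of (3.1) in each factor and use the weights (3.3). The equations of $W$ are homogeneous for these weights, and $W$ meets the torus. We find

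$$\frac\delta\theta=1+(q-1)\Big(\varepsilon M-\frac1q\Big)<\frac2q<c .$$

So Lemma 1(b) applies.

**The variety $W$ is terminal.** Let $E$ be an exceptional divisor over $W$, and let $\nu=\operatorname{ord}_E$. By symmetry we may assume $\nu(t)\ge0$. Put $\beta=dt\wedge\bigwedge_j(dy_j\wedge dz_j)$. We claim that

$$\nu(\beta)\ge\frac2q\sum_j\nu(g_j).\tag{6.1}$$

Define

$$(h_j,\zeta_j,\tau_j)=\begin{cases}(z_j,\ y_j/z_j,\ \zeta_j^q+t)&\text{if }\nu(y_j)\ge\nu(z_j),\\ (y_j,\ z_j/y_j,\ 1+t\zeta_j^q)&\text{otherwise.}\end{cases}$$

Then $g_j=h_j^q\tau_j$ and $dy_j\wedge dz_j=\pm h_j\,dh_j\wedge d\zeta_j$. Let $n_j=\nu(\tau_j)\ge0$, and note that $n_j=0$ in the second case. By (2.1), the claim follows from

$$\nu(dt\wedge d\zeta_1\wedge\dots\wedge d\zeta_{q-1})\ge\frac2q\sum_jn_j.\tag{6.2}$$

Reorder the factors so that $n_1$ is maximal. We may assume $n_1>0$, and then $dt=d\tau_1$. If $j\ge2$ and $n_j>0$, then $(\zeta_j-\zeta_1)^q=\tau_j-\tau_1$, so $\nu(\zeta_j-\zeta_1)\ge n_j/q$. For these $j$, replace $d\zeta_j$ by $d(\zeta_j-\zeta_1)$ in the wedge product. The left side of (6.2) is then at least

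$$n_1+\frac1q\sum_{j\ge2}n_j .$$

Since $\sum_{j\ge2}n_j\le(q-2)n_1$, this proves (6.2), and hence (6.1).

Now put $d_j=\min_ia_i\nu(x_{ji})$, attained at $i=i(j)$. The equations of $W$ give $\nu(g_j)\ge d_j$. If every $d_j$ is zero, the centre of $E$ meets the smooth locus, so $A_W(E)\ge2$. Otherwise, write a generator of $\omega_W$, up to a nonzero constant, as

$$\omega=\beta\wedge\bigwedge_j\frac{\bigwedge_{i\ne i(j)}dx_{ji}}{x_{j,i(j)}^{\,a_{i(j)}-1}}.$$

By (2.1) and (6.1),

$$A_W(E)\ge\sum_j\Big(\frac{2d_j}q+\sum_i\nu(x_{ji})-d_j\Big)\ge\sum_j\Psi(d_j)>1 .$$

So $W$ is terminal. ∎

## References

[By] A. Bydlon, *Counterexamples to Bertini theorems for test ideals*, arXiv:1608.08156.

[CEKZ] P. Cascini, S. Ejiri, J. Kollár, L. Zhang, *Subadditivity of Kodaira dimension does not hold in positive characteristic*, Comment. Math. Helv. 96 (2021).

[CGM] C. Cumino, S. Greco, M. Manaresi, *Hyperplane sections of weakly normal varieties in positive characteristic*, Proc. Amer. Math. Soc. 106 (1989).

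[ETW] L. Esser, B. Totaro, C. Wang, *Varieties of general type with doubly exponential asymptotics*, arXiv:2109.13383.

[HH] M. Hochster, C. Huneke, *Tight closure and strong F-regularity*, Mém. Soc. Math. France 38 (1989).

[HW] N. Hara, K.-i. Watanabe, *F-regular and F-pure rings vs. log terminal and log canonical singularities*, J. Algebraic Geom. 11 (2002).

[Ko] J. Kollár, *Singularities of the Minimal Model Program*, Cambridge University Press, 2013.

[PS] T. Polstra, A. Simpson, *Bertini's theorem for F-rationality is false*, arXiv:2609.18921.

[Re] M. Reid, *Canonical 3-folds*, Journées de géométrie algébrique d'Angers, 1980.

[Sa] K. Sato, *General hyperplane sections of log canonical threefolds in positive characteristic*, arXiv:2303.14599.

[Sc] S. Schröer, *Weak del Pezzo surfaces with irregularity*, Tohoku Math. J. 59 (2007).

[Se] A. Seidenberg, *The hyperplane sections of normal varieties*, Trans. Amer. Math. Soc. 69 (1950).

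[ST] K. Sato, S. Takagi, *General hyperplane sections of threefolds in positive characteristic*, arXiv:1703.00770.

[SZ] K. Schwede, W. Zhang, *Bertini theorems for F-singularities*, arXiv:1112.2161.

[Ta] H. Tanaka, *Bertini theorems admitting base changes*, arXiv:2208.00254.
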